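\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\title{Blow-up sets for the Yamabe equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n \geq 3$ with positive Yamabe constant $Y(g)$. Up to scaling, the metrics of constant scalar curvature conformal to $g$ correspond to the positive solutions of
\begin{equation}
\label{yamabe}
L_g u := -\Delta_g u + \frac{n-2}{4(n-1)} \, R_g \, u = n(n-2) \, u^{\frac{n+2}{n-2}}.
\end{equation}
A sequence of solutions $u_\nu$ blows up at $x$ if $u_\nu(x_\nu) \to \infty$ for some points $x_\nu \to x$. The \emph{blow-up set} $\Sigma(g)$ consists of all points at which some sequence of solutions blows up. It is closed and conformally invariant, and it is empty precisely when the space of solutions is compact. For the round sphere it is the whole manifold.

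R.~Schoen conjectured that $\Sigma(g)$ is empty in every other conformal class, and proved this for locally conformally flat metrics \cite{Schoen}. After the work in \cite{Li-Zhu}, \cite{Druet}, \cite{Marques1}, \cite{Li-Zhang2}, the conjecture was established for $n \leq 24$ by M.~Khuri, F.~Marques, and R.~Schoen \cite{KMS}. It was disproved for $n \geq 52$ by S.~Brendle \cite{Brendle}, and for $25 \leq n \leq 51$ by Brendle and Marques \cite{BM}. L.~Gong and Y.Y.~Li \cite{Gong-Li} later found solutions of unbounded volume. Marques \cite{Marques2} and Gong, Li, and A.~Matos \cite{GLM} determined the orders to which the Weyl tensor can vanish at a blow-up point; the latter paper produces blow-up on every manifold of dimension $n \geq 25$ that carries positive scalar curvature. In each of these constructions the solutions concentrate at a single point.

This leaves the question of how much of the conjecture survives for $n \geq 25$: which sets occur as $\Sigma(g)$? We show that the answer is topological. Let us call $TM$ \emph{M\"obius flat} over a subset $X \subset M$ if the Lorentzian vector bundle $TM|_X \oplus \mathbb{R}^{1,1}$ has local trivializations whose transition functions are locally constant with values in $O(n+1,1)$. This condition does not depend on the Riemannian metric. By a \emph{polyhedron} we mean a subcomplex of a smooth triangulation of $M$. A metric is \emph{non-round} if it is not conformally equivalent to the round sphere. All metrics are of class $C^\infty$.

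\begin{theorem}
Let $M$ be a closed connected manifold of dimension $n \geq 25$ which carries a metric $g_0$ of positive scalar curvature, and let $K \subset M$ be closed.
\begin{itemize}
\item[(i)] If $K = \Sigma(g)$ for a non-round metric $g$, then $K$ is nowhere dense, and $TM$ is M\"obius flat over every polyhedron contained in $K$.
\item[(ii)] If $K$ is nowhere dense and $TM$ is M\"obius flat over a neighborhood of $K$, then $K = \Sigma(g)$ for a non-round metric $g$ with $Y(g)$ arbitrarily close to $Y(g_0)$.
\item[(iii)] The metric in (ii) can be chosen with the following property. For every non-empty closed set $S \subset K$ and every probability measure $\theta$ on $S$, there are solutions $u_\nu$ which blow up at each point of $S$ and tend to zero locally uniformly on $M \setminus S$, whose volumes tend to infinity, and whose normalized volume measures converge weakly to $\theta$.
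\end{itemize}
\end{theorem}

The volume measure of a solution $u$ is $u^{\frac{2n}{n-2}} \, dvol_g$. The conditions in (i) and (ii) coincide in the following cases.

\begin{corollary}
\label{classification}
Let $M$ be as in the theorem, and consider non-round metrics on $M$.
\begin{itemize}
\item[(i)] If $M = S^n$, the blow-up sets are exactly the closed nowhere dense sets.
\item[(ii)] A polyhedron $P$ is a blow-up set if and only if $\dim P < n$ and $TM$ is M\"obius flat over $P$. If $P$ is simply connected and $\dim P < n$, the second condition means that $TM|_P$ is trivial.
\item[(iii)] Every closed nowhere dense subset of $M$ is a blow-up set if and only if $TM$ is M\"obius flat over the complement of a point. If $M$ is simply connected, this means that the complement of a point is parallelizable.
\end{itemize}
\end{corollary}

Thus the a priori estimate predicted by Schoen always holds locally on an open dense set, and on the sphere nothing more can be said about that set. On other manifolds, characteristic classes force further estimates. In $\mathbb{CP}^k$ with $k \geq 13$, for instance, a projective line is a blow-up set if and only if $k$ is odd, because $w_2$ evaluates on it to $k+1$ modulo $2$. No blow-up set contains a projective plane, because $p_1$ evaluates on it to $k+1$.

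The result has two limitations. For wild subsets of a general manifold, we do not close the gap between (i) and (ii). Moreover, we introduce no new local mechanism for blow-up: the model for a single bubble is taken from \cite{Brendle} and \cite{BM}. The main new ingredient is a flexibility theorem, valid for all $n \geq 3$. It says that the germ of a metric along any polyhedron of positive codimension can be prescribed arbitrarily, with an arbitrarily small change in a positive Yamabe constant.

Section 2 derives the necessary conditions. Section 3 proves the flexibility theorem and uses it to make a metric of positive Yamabe constant conformally flat near $K$. In Section 4, we insert finitely many bubbles in a way that is stable under perturbations of the metric. Section 5 completes the proof by a Baire category argument.

\section{Obstructions to blow-up}

In this section, $n \geq 25$ and $Y(g) > 0$. (If $Y(g) \leq 0$, then (\ref{yamabe}) has no positive solution.) We use three known results.
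\begin{itemize}
\item[(A)] The tensors $W_g$ and $\nabla W_g$ vanish at every point of $\Sigma(g)$. This is due to Y.Y.~Li and L.~Zhang \cite{Li-Zhang2}; see also \cite{GLM}, Section 1.1.
\item[(B)] A positive solution of (\ref{yamabe}) on the Euclidean ball $B_3$ satisfies $\max_{\overline{B}_1} u \cdot \min_{\overline{B}_2} u \leq C(n)$. This is Schoen's Harnack inequality; a proof is given in \cite{Li-Zhang1}.
\item[(C)] If $g$ is non-round and Euclidean in a chart around the point $0$, then the Green's function $G(x,0)$ of $L_g$ is a positive multiple of $|x|^{2-n} + A + O(|x|)$ with $A > 0$. This is a consequence (see \cite{Lee-Parker}) of the positive mass theorem \cite{Schoen-Yau}, which holds for spin manifolds by \cite{Witten} and in general by \cite{Brendle-Wang}.
\end{itemize}
The following is a local version of Schoen's argument in \cite{Schoen}. It requires no control on the solutions outside the conformally flat region.

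\begin{proposition}
\label{flat.region}
If $g$ is non-round and conformally flat near a point $x_0$, then $x_0 \notin \Sigma(g)$.
\end{proposition}

\textbf{Proof.}
After a conformal change, $g$ is Euclidean on a coordinate ball $B_3$ centered at $x_0 = 0$. Suppose that $u_\nu$ blows up at $0$, and put $\Lambda_\nu = \max_{\overline{B}_1} u_\nu$. Since $G$ has a positive lower bound, we have $\min_M u_\nu \geq c \int_M u_\nu^{\frac{n+2}{n-2}}$. By (B), the measures
\[\sigma_\nu = n(n-2) \, \Lambda_\nu \, u_\nu^{\frac{n+2}{n-2}} \, dvol_g\]
have bounded mass. We pass to a subsequence such that $\sigma_\nu \to \sigma$ weakly. Then the functions $w_\nu = \Lambda_\nu u_\nu$ are bounded in $L^1$, and converge as distributions to $w = \int_M G(\cdot,y) \, d\sigma(y)$.

Let $y \in B_{1/2}$ be a point at which some further subsequence blows up, and let $0 < r < \frac{1}{4}$. Along that subsequence, choose $y_\nu$ to maximize $(r-|x-y|)^{\frac{n-2}{2}} \, u_\nu(x)$ on $\overline{B}_r(y)$, and put $a_\nu = u_\nu(y_\nu) \leq \Lambda_\nu$. The maximum tends to infinity, so $u_\nu \leq 2^{\frac{n-2}{2}} a_\nu$ on the ball of radius $a_\nu^{-\frac{2}{n-2}}$ around $y_\nu$ for large $\nu$. By the interior gradient estimate, $u_\nu \geq \frac{1}{2} a_\nu$ on a concentric ball of comparable radius. Hence
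\[\sigma_\nu(\overline{B}_r(y)) \geq c(n) \, \Lambda_\nu \, a_\nu^{-1} \geq c(n).\]
Since $r$ is arbitrary, $\sigma(\{y\}) \geq c(n)$. There are therefore only finitely many such points $y$, and $0$ is one of them.

Choose $r > 0$ so that the $u_\nu$ are locally uniformly bounded on $B_{2r} \setminus \{0\}$. On this set $w_\nu$ solves a linear equation with locally bounded coefficients, so the $w_\nu$ are locally uniformly bounded by the linear Harnack inequality. It follows that $u_\nu \to 0$ and $w_\nu \to w$ in $C^1_{loc}(B_{2r} \setminus \{0\})$, and that the restriction of $\sigma$ to $B_{2r}$ is a positive multiple of $\delta_0$. The rest of $\sigma$ contributes a non-negative harmonic function to $w$ on $B_{2r}$. By (C), we have $w = a \, (|x|^{2-n} + h)$ on $B_{2r}$, where $a > 0$, $h$ is harmonic, and $h(0) \geq A > 0$.

The Pohozaev identity gives
\[\int_{\partial B_r} \Big ( \frac{n-2}{2} \, u_\nu \, \partial_r u_\nu - \frac{r}{2} \, |du_\nu|^2 + r \, (\partial_r u_\nu)^2 + \frac{(n-2)^2}{2} \, r \, u_\nu^{\frac{2n}{n-2}} \Big ) = 0.\]
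After multiplication by $\Lambda_\nu^2$, the left hand side converges to the non-zero number $-\frac{1}{2} (n-2)^2 \, |S^{n-1}| \, a^2 \, h(0)$. This is a contradiction. \\

\begin{corollary}
\label{nowhere.dense}
If $g$ is non-round, then $\Sigma(g)$ is nowhere dense.
\end{corollary}

\textbf{Proof.}
By (A) and the Weyl-Schouten theorem, $g$ is conformally flat near each interior point of $\Sigma(g)$. Proposition \ref{flat.region} shows that no such point exists. \\

\begin{proposition}
\label{obstruction}
The bundle $TM$ is M\"obius flat over every polyhedron $P \subset \Sigma(g)$.
\end{proposition}

\textbf{Proof.}
Let $A_g$ be the Schouten tensor, viewed as an endomorphism. The tractor connection on $\mathbb{R} \oplus TM \oplus \mathbb{R}$ is defined by
\[\nabla_X (s,V,t) = \big ( X(s) - \langle X,V \rangle, \; \nabla_X V + t X + s A_g X, \; X(t) - \langle A_g X,V \rangle \big ).\]
It preserves the Lorentzian form $2st + |V|^2$, and the components of its curvature are the Weyl tensor and the Cotton tensor (see \cite{BEG}). The Cotton tensor is a constant multiple of the divergence of $W_g$. By (A), the curvature vanishes at all points of $P$, so the connection is flat on each closed simplex of $P$.

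At each vertex $v$ of $P$, choose a Lorentz-orthonormal frame and extend it by parallel transport over each simplex containing $v$. Two such simplices meet in a face containing $v$, so this defines a continuous frame on the open star of $v$. If $x$ lies in the open stars of $v$ and $v'$, then every simplex containing $x$ contains both vertices, and both frames are parallel on it. The transition function is thus constant near $x$. \\

\section{Prescribing the metric near a polyhedron}

In this section, $n \geq 3$. We fix an open interval in $(0,\infty)$ containing $Y(g_0)$, and denote by $\mathcal{P}$ the set of metrics whose Yamabe constant lies in this interval. This set is invariant under diffeomorphisms and conformal changes. It is open in the $C^\infty$-topology by the following observation.

\begin{proposition}
\label{continuity}
Let $g \in \mathcal{P}$. Suppose that $g_\nu \to g$ uniformly and $\nabla g_\nu \to 0$ in $L^n$, where $\nabla$ is the connection of $g$. Then $g_\nu \in \mathcal{P}$ for large $\nu$.
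\end{proposition}

\textbf{Proof.}
The scalar curvature is linear in the second derivatives of the metric. Hence we can write $R_{g_\nu} \, dvol_{g_\nu} = (R_g + \text{\rm div}_g X_\nu + f_\nu) \, dvol_g$, where
\[|X_\nu| \leq C \, |\nabla g_\nu|, \qquad |f_\nu| \leq C \, |g_\nu - g| + C \, |\nabla g_\nu|^2.\]
Integration by parts and the Sobolev inequality give
\[\bigg | \int_M (\text{\rm div}_g X_\nu + f_\nu) \, u^2 \, dvol_g \bigg | \leq C \, \big ( \|X_\nu\|_{L^n} + \|f_\nu\|_{L^{n/2}} \big ) \, \|u\|_{H^1}^2.\]
Thus the quadratic forms of $L_{g_\nu}$ converge in norm on $H^1(M)$ to that of $L_g$, which is coercive. The volume forms converge uniformly, so $Y(g_\nu) \to Y(g)$. \\

We will use this when $\nabla g_\nu$ is bounded and supported in a set whose volume tends to zero.

In the next two propositions, $\Omega \subset M$ is open, and $D$ is a submanifold which is closed in $\Omega$ and identified with $\mathbb{R}^k$, where $k < n$. We use tubular coordinates $(x,y) \in \mathbb{R}^k \times \mathbb{R}^{n-k}$ inside $\Omega$ with $D = \{y=0\}$. We fix a compactly supported cutoff function $0 \leq \chi(y) \leq 1$ which equals $1$ for $|y| \leq 1$. A \emph{modification} of $g \in \mathcal{P}$ is a metric in $\mathcal{P}$ which agrees with $g$ outside a compact subset of $\Omega$.

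The first step uses the corrugations of J.~Nash \cite{Nash} and N.~Kuiper \cite{Kuiper}. The point is that the error left by a single corrugation can be absorbed into the ambient metric, so that no infinite iteration is needed.

\begin{proposition}
\label{corrugation}
Suppose that $g \in \mathcal{P}$ induces the metric $\gamma$ on $D$. Let $a \in C_c^\infty(D)$, and let $\ell$ be a non-zero linear function on $D$. Then some modification of $g$ induces the metric $\gamma + a^2 \, d\ell^2$.
\end{proposition}

\textbf{Proof.}
Choose the coordinates so that $e_1 = \partial / \partial y_1$ is a unit normal along $D$. Put $Z = |\nabla \ell|^{-2} \, \nabla \ell$ and $b = a \, |\nabla \ell|$, where the gradient and norm refer to $\gamma$.

Let $\tau: \mathbb{R} \to [-1,1]$ be smooth with $\tau(t+\pi) = -\tau(t)$, and let $J(s)$ be the average of $\cos(s \tau(t))$ over a period. By taking $|\tau| = 1$ on most of the period, we arrange that $J(\frac{\pi}{2}) < (1 + \max b^2)^{-1/2}$. The function $J$ is even, $J(0) = 1$, $J''(0) < 0$, and $J' < 0$ on $(0,\frac{\pi}{2}]$. Hence $\text{\rm sign}(s) \, (1-J(s))^{1/2}$ is smooth with positive derivative on $[-\frac{\pi}{2},\frac{\pi}{2}]$. Equating it to the smooth function $\text{\rm sign}(b) \, (1-(1+b^2)^{-1/2})^{1/2}$, we obtain a smooth function $s(x)$, vanishing where $a$ vanishes, such that $\max |s| < \frac{\pi}{2}$ and $J(s) = (1+b^2)^{-1/2}$. The functions
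\begin{align*}
\alpha(x,t) &= \int_0^t \Big ( \sqrt{1+b(x)^2} \, \cos(s(x) \tau(t')) - 1 \Big ) \, dt', \\
\beta(x,t) &= \int_0^t \sqrt{1+b(x)^2} \, \sin(s(x) \tau(t')) \, dt'
\end{align*}
are then $2\pi$-periodic in $t$, vanish where $a$ vanishes, and satisfy
\[(1+\alpha_t)^2 + \beta_t^2 = 1+b^2, \qquad 1 + \alpha_t \geq c > 0.\]

Define $f_\nu(x) = (\phi_\nu(x),q_\nu(x) \, e_1)$, where
\[\phi_\nu(x) = x + \frac{\alpha(x,\nu \ell(x))}{\nu} \, Z(x), \qquad q_\nu(x) = \frac{\beta(x,\nu \ell(x))}{\nu \, |\nabla \ell|}.\]
We have $f_\nu^* g = \Gamma(x,\nu \ell(x),\nu^{-1})$ for a smooth function $\Gamma$ which is periodic in its second argument. Moreover,
\[\Gamma(x,t,0) = \gamma + (2\alpha_t + \alpha_t^2 + \beta_t^2) \, |\nabla \ell|^{-2} \, d\ell^2 = \gamma + a^2 \, d\ell^2.\]
Therefore the error $E_\nu = f_\nu^* g - \gamma - a^2 \, d\ell^2$ satisfies $|E_\nu| \leq C \nu^{-1}$ and $|\partial E_\nu| \leq C$, and it vanishes outside the support of $a$.

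For $0 \leq \kappa \leq 1$, the map $x \mapsto x + \kappa (\phi_\nu(x) - x)$ has Jacobian $1 + \kappa \alpha_t + O(\nu^{-1})$, which has a uniform positive lower bound for large $\nu$. This map is the identity outside a compact set, so it is a diffeomorphism of $\mathbb{R}^k$. The first derivatives of $\phi_\nu^{-1}$ are bounded, and its second derivatives are $O(\nu)$. Hence $\tilde{E}_\nu = (\phi_\nu^{-1})^* E_\nu$ obeys the same bounds as $E_\nu$. We regard $\tilde{E}_\nu$ as a tensor on $\mathbb{R}^k \times \mathbb{R}^{n-k}$ by pulling it back under the projection, and put
\[g_\nu = g - \chi(\nu y / C_0) \, \tilde{E}_\nu,\]
where $C_0 > \sup_\nu \max \nu |q_\nu|$. Then $f_\nu^* g_\nu = \gamma + a^2 \, d\ell^2$. Furthermore, $g_\nu - g$ is $O(\nu^{-1})$, has bounded first derivatives, and is supported in a set of volume $O(\nu^{k-n})$. By Proposition \ref{continuity}, $g_\nu \in \mathcal{P}$ for large $\nu$.

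Finally, $f_\nu$ extends to the compactly supported diffeomorphism $\Phi = \Phi_2 \circ \Phi_1$, where
\begin{align*}
\Phi_1(x,y) &= \big ( x + \chi(y) \, (\phi_\nu(x)-x), \, y \big ), \\
\Phi_2(x,y) &= \big ( x, \, y + \chi(y) \, q_\nu(\phi_\nu^{-1}(x)) \, e_1 \big ).
\end{align*}
Here $\Phi_2$ is a diffeomorphism for large $\nu$ because $q_\nu \to 0$ uniformly. The metric $\Phi^* g_\nu$ is the required modification. \\

\begin{proposition}
\label{germ}
Let $g \in \mathcal{P}$, and let $\hat{g}$ be a metric on $M$ which agrees with $g$ near all points of $D$ outside a compact subset of $D$. Then some modification of $g$ agrees with $\hat{g}$ in a neighborhood of $D$.
\end{proposition}

\textbf{Proof.}
Assume first that the induced metrics $\gamma$ and $\hat{\gamma}$ on $D$ coincide. Let $g_s = (1-s) g + s \hat{g}$. At each point of $D$, apply the Gram-Schmidt process for $g_s$ to the coordinate frame, starting with the vectors tangent to $D$. Let $T_s(x)$ be the linear map taking the resulting frame to the one for $s=0$. Then $T_s^* g = g_s$, and $T_s$ is the identity on $TD$. Outside a compact set of points $x$, it is the identity on the whole tangent space. The time-dependent vector field
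\[X_s(x,y) = \chi(y) \, \dot{T}_s(x) \, T_s(x)^{-1} \, (0,y)\]
has compact support and vanishes on $D$, and its differential along $D$ is $\dot{T}_s T_s^{-1}$. Its time one map $\Phi$ therefore fixes $D$ and has differential $T_1$ there. Thus $g' = \Phi^* g$ agrees with $\hat{g}$ at each point of $D$.

Choose $\psi \in C_c^\infty(D)$ equal to $1$ near the compact set of points of $D$ at which the germs of $g'$ and $\hat{g}$ differ. The metric
\[g' + \psi(x) \, \chi(\nu y) \, (\hat{g} - g')\]
agrees with $\hat{g}$ near $D$. Since $|\hat{g} - g'| \leq C |y|$ on the support of the cutoff, the added term is $O(\nu^{-1})$ with bounded first derivatives. Proposition \ref{continuity} shows that this metric lies in $\mathcal{P}$ for large $\nu$.

In general, choose $\psi \in C_c^\infty(D)$ equal to $1$ on the support of $\hat{\gamma} - \gamma$. For every constant $\Lambda$, we have
\[(1 + \Lambda^2 \psi^2) \, \hat{\gamma} - \gamma = \psi^2 \, \big ( (1+\Lambda^2) \, \hat{\gamma} - \gamma \big ).\]
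We take $\Lambda$ so large that the last factor is positive definite. Near each point, a positive definite tensor is a combination of finitely many squares $d\ell^2$ with smooth positive coefficients. Using a partition of unity consisting of squares, we can write the right hand side as a finite sum $\sum_j a_j^2 \, d\ell_j^2$ with $a_j \in C_c^\infty(D)$. Applying Proposition \ref{corrugation} once for each term, we obtain a modification of $g$ which induces $(1 + \Lambda^2 \psi^2) \, \hat{\gamma}$. By the first part of the proof, a further modification agrees with $(1 + \Lambda^2 \psi(x)^2 \chi(y)) \, \hat{g}$ near $D$. It remains to divide by this conformal factor. \\

\begin{proposition}
\label{flexibility}
Let $P \subset M$ be a polyhedron with $\dim P < n$, and let $\hat{g}$ be any metric defined near $P$. Then some metric in $\mathcal{P}$ agrees with $\hat{g}$ in a neighborhood of $P$.
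\end{proposition}

\textbf{Proof.}
Extend the germ of $\hat{g}$ to $M$, and list the simplices of $P$ in order of increasing dimension. We start with $g_0$. Suppose that $g \in \mathcal{P}$ agrees with $\hat{g}$ near the union $P'$ of the first $j$ simplices. Let $D$ be the interior of the next simplex, and let $\Omega = M \setminus P'$. The boundary of this simplex lies in $P'$, so Proposition \ref{germ} applies. It yields a metric in $\mathcal{P}$ which agrees with $\hat{g}$ near $P' \cup D$. \\

For related flexibility results, see \cite{Bar-Hanke}, which treats deformations that preserve a lower order jet along a closed set, and \cite{SWW}, where arbitrary boundary metrics are extended to metrics of positive scalar curvature.

The next statement is a standard application of the transversality theorem of M.~Gromov \cite{Gromov} and A.~Phillips \cite{Phillips}. That theorem concerns a manifold $U$ without closed components and a foliated manifold $X$ with normal bundle $\mathcal{N}$. It asserts that a continuous map $U \to X$ which is covered by a fiberwise surjective bundle map $TU \to \mathcal{N}$ is homotopic to a smooth map transverse to the foliation.

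\begin{proposition}
\label{flat.structure}
If $TM$ is M\"obius flat over an open set $U \neq M$, then $U$ carries a locally conformally flat metric.
\end{proposition}

\textbf{Proof.}
Let $X \to U$ be the bundle of null lines in $TU \oplus \mathbb{R}^{1,1}$. Its fiber is $S^n$, and its transition functions are locally constant M\"obius transformations. The local projections to $S^n$ define a foliation of $X$, whose normal space at a null line $l$ is $\text{\rm Hom}(l,l^\perp/l)$. A fixed null vector in $\mathbb{R}^{1,1}$ defines a continuous section of $X$ along which the normal bundle is isomorphic to $TU$. Since $M$ is connected, $U$ has no closed component. Hence there is a smooth map $U \to X$ transverse to the foliation. Its compositions with the local projections are local diffeomorphisms into $S^n$ which differ by M\"obius transformations. They define a flat conformal structure on $U$. \\

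\begin{corollary}
\label{background}
Let $K$ be closed and nowhere dense, and suppose that $TM$ is M\"obius flat over an open set $U \supset K$. Then some metric in $\mathcal{P}$ is locally conformally flat near $K$.
\end{corollary}

\textbf{Proof.}
Triangulate $M$ so finely that the closed $n$-simplices which meet $K$ lie in $U$, and let $P$ be the union of their boundaries. After removing from $U$ a point not in $P$, we apply Propositions \ref{flat.structure} and \ref{flexibility}. This gives a metric $g \in \mathcal{P}$ which is locally conformally flat on an open set $V \supset P$.

Since $K$ is nowhere dense, the interior of each of these $n$-simplices contains a ball disjoint from $K$. A diffeomorphism supported in the interior expands this ball until it covers the part of the simplex outside $V$. Together, these maps form a diffeomorphism $\Phi$ of $M$ with $\Phi(K) \subset V$. The metric $\Phi^* g$ has the required property. \\

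\section{Solutions with several bubbles}

From now on, $n \geq 25$. We work with the functional
\[I_g(u) = \int \Big ( |du|_g^2 + \frac{n-2}{4(n-1)} \, R_g \, u^2 - (n-2)^2 \, |u|^{\frac{2n}{n-2}} \Big ) \, dvol_g.\]
Let $\mathcal{E}$ be the completion of $C_c^\infty(\mathbb{R}^n)$ in the norm $\|du\|_{L^2}$. For $z = (\xi,\varepsilon) \in \mathbb{R}^n \times (0,\infty)$, we put
\[u_z(x) = \Big ( \frac{\varepsilon}{\varepsilon^2 + |x-\xi|^2} \Big )^{\frac{n-2}{2}}, \qquad \varphi_{z,k} = \varepsilon \, u_z^{\frac{4}{n-2}} \, \partial_k u_z,\]
where $\partial_0,\hdots,\partial_n$ denote the derivatives with respect to $\varepsilon,\xi_1,\hdots,\xi_n$. Let $\mathcal{E}_z$ be the space of all $w \in \mathcal{E}$ with $\int \varphi_{z,k} \, w = 0$ for each $k$. The number $\omega = \int u_z^{\frac{2n}{n-2}}$ is independent of $z$. So is the matrix $\int \varphi_{z,k} \, \varepsilon \, \partial_l u_z$, which is diagonal and invertible. For the Euclidean metric, the restriction of $I''(u_z)$ to $\mathcal{E}_z$ has trivial kernel (\cite{Brendle}, Proposition 4).

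Let $m = 8$ if $25 \leq n \leq 51$, and $m = 4$ if $n \geq 52$. Let $\overline{H}$ be the trace-free symmetric polynomial tensor of degree $m$ defined in Section 3 of \cite{BM} and of \cite{Brendle}, respectively. Fix a cutoff function $\eta$ which equals $1$ on $B_{1/2}$ and is supported in $B_1$. For $\mu > 0$ and $0 < \lambda \leq \frac{1}{2}$, define a metric on $\mathbb{R}^n$ by
\[\gamma_\lambda(x) = \exp \big ( \mu \, \eta(x) \, \lambda^m \, \overline{H}(x/\lambda) \big ).\]
Since $\lambda^m \overline{H}(x/\lambda)$ is a polynomial in $(\lambda,x)$, this family extends smoothly to $\lambda = 0$. As $\mu \to 0$, it converges smoothly to the Euclidean metric, uniformly in $\lambda$. We quote the following result.

\begin{proposition}[Brendle; Brendle and Marques]
\label{model}
There are a closed ball $Q \subset \mathbb{R}^n \times (0,\infty)$ and a continuous function $F$ on $Q$, attaining its minimum only at the center, with the following property. Fix $\mu > 0$ sufficiently small. For each $z \in \lambda Q$ there is a function $v_z \in u_z + \mathcal{E}_z$ such that $I'_{\gamma_\lambda}(v_z)$ vanishes on $\mathcal{E}_z$, and
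\begin{align*}
\|v_z - u_z\|_{\mathcal{E}} &= O(\lambda^m), \\
I_{\gamma_\lambda}(v_z) &= 2(n-2) \, \omega + \mu^2 \lambda^{2m} \, F(z/\lambda) + o(\lambda^{2m})
\end{align*}
as $\lambda \to 0$, uniformly in $z$.
\end{proposition}

For $n \leq 51$, this is contained in Propositions 2 and 5, Corollary 23, and the proof of Proposition 24 in \cite{BM}, with $\rho = \frac{1}{2}$. For $n \geq 52$, see Propositions 5 and 7 and Sections 4 and 5 in \cite{Brendle}.

We can write
\begin{equation}
\label{multipliers}
I'_{\gamma_\lambda}(v_z) \, \psi = \sum_{k=0}^n b_k \int_{\mathbb{R}^n} \varphi_{z,k} \, \psi
\end{equation}
for all $\psi \in \mathcal{E}$. Taking $\psi = \varepsilon \, \partial_l u_z$ shows that the $b_k$ are bounded. For $\lambda \leq r \leq 1$, a direct computation gives
\begin{equation}
\label{tails}
\|u_z\|_{L^{\frac{2n}{n-2}}(\mathbb{R}^n \setminus B_r)} \leq C \, \Big ( \frac{\lambda}{r} \Big )^{\frac{n-2}{2}}, \quad \|\varphi_{z,k}\|_{L^{\frac{2n}{n+2}}(\mathbb{R}^n \setminus B_r)} \leq C \, \Big ( \frac{\lambda}{r} \Big )^{\frac{n+2}{2}}.
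\end{equation}
In this section, $\chi$ denotes a cutoff function on $\mathbb{R}^n$ with $0 \leq \chi \leq 1$ which equals $1$ on $B_1$ and is supported in $B_2$.

\begin{proposition}
\label{decay}
We have $\|(1-\chi) \, v_z\|_{\mathcal{E}} = o(\lambda^m)$, uniformly for $z \in \lambda Q$.
\end{proposition}

\textbf{Proof.}
Let $r = \lambda^{1/4}$. Define $\zeta = 0$ on $B_r$, $\zeta = 1 - \frac{\log |x|}{\log r}$ on $B_1 \setminus B_r$, and $\zeta = 1$ elsewhere. Then $\|d\zeta\|_{L^n} \to 0$. Since $\frac{3}{8} (n-2) > m$, it follows from (\ref{tails}) and Proposition \ref{model} that
\[\|v_z\|_{L^{\frac{2n}{n-2}}(\mathbb{R}^n \setminus B_r)} = O(\lambda^m), \qquad \|\varphi_{z,k}\|_{L^{\frac{2n}{n+2}}(\mathbb{R}^n \setminus B_r)} = o(\lambda^m).\]
We put $\psi = \zeta^2 v_z$ in (\ref{multipliers}) and use the identity $\langle dv,d(\zeta^2 v) \rangle = |d(\zeta v)|^2 - v^2 |d\zeta|^2$. For small $\mu$, the operator $L_{\gamma_\lambda}$ is uniformly coercive on $\mathcal{E}$. The H\"older and Sobolev inequalities therefore give
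\[c \, \|\zeta v_z\|_{\mathcal{E}}^2 \leq C \, \lambda^{2m} \, \|d\zeta\|_{L^n}^2 + C \, \lambda^{\frac{4m}{n-2}} \, \|\zeta v_z\|_{\mathcal{E}}^2 + o(\lambda^m) \, \|\zeta v_z\|_{\mathcal{E}}.\]
Hence $\|\zeta v_z\|_{\mathcal{E}} = o(\lambda^m)$. The assertion follows, since $(1-\chi) v_z = (1-\chi) \zeta v_z$. \\

\begin{proposition}
\label{gluing}
Suppose that $g \in \mathcal{P}$ is conformally flat near the distinct points $x_1,\hdots,x_N$. Let $\Omega$ be a neighborhood of these points, and let $\mathcal{U} \subset \mathcal{P}$ be an open neighborhood of $g$. For each small $\lambda > 0$, there are a metric $g_\lambda$ which agrees with $g$ outside $\Omega$ and an open set $\mathcal{U}_\lambda$ with $g_\lambda \in \mathcal{U}_\lambda \subset \mathcal{U}$, such that every metric in $\mathcal{U}_\lambda$ admits a positive solution $u$ of (\ref{yamabe}) with the following properties. As $\lambda \to 0$, uniformly over $\mathcal{U}_\lambda$,
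\begin{itemize}
\item[(i)] the volume measure of $u$ converges weakly to $\omega \sum_i \delta_{x_i}$;
\item[(ii)] $u \to 0$ locally uniformly on $M \setminus \{x_1,\hdots,x_N\}$;
\item[(iii)] the supremum of $u$ over any fixed neighborhood of any $x_i$ tends to infinity.
\end{itemize}
\end{proposition}

\textbf{Proof.}
The statement is invariant under a fixed conformal change. We may thus assume that $g$ is Euclidean on disjoint coordinate balls $B_3$, centered at the $x_i$ and contained in $\Omega$. Let $g_\lambda$ equal $\gamma_\lambda$ on each of these balls and $g$ elsewhere. We fix $\mu$ so small that $g_\lambda \in \mathcal{U}$ for all $\lambda \in [0,\frac{1}{2}]$. In particular, the operators $L_{g_\lambda}$ are uniformly coercive. Below, $\|\cdot\|$ is the norm of $H^1(M)$, and constants may depend on all data fixed so far.

For $\mathbf{z} = (z_1,\hdots,z_N) \in \lambda Q^N$, we put
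\[U = \sum_i \chi u_{z_i}, \quad V = \sum_i \chi v_{z_i}, \quad \psi_{ik} = \chi \varphi_{z_i,k}, \quad Z_{ik} = \lambda \chi \, \partial_k u_{z_i},\]
where each function with index $i$ is placed in the $i$-th ball. Let $H_{\mathbf{z}}$ be the space of all $w \in H^1(M)$ with $\int \psi_{ik} \, w \, dx = 0$ for all $i,k$. The $Z_{ik}$ are bounded in $H^1(M)$, and the matrix $\int \psi_{ik} Z_{jl} \, dx$ has uniformly bounded inverse for small $\lambda$.

\emph{Step 1: The approximate solution.} Let $\tilde{\chi}$ be a cutoff function which equals $1$ on $B_2$ and is supported in $B_3$. For $w \in H_{\mathbf{z}}$, let $w_i$ be its restriction to the $i$-th ball. By Proposition \ref{decay},
\[I'_{g_\lambda}(V) \, w = \sum_i I'_{\gamma_\lambda}(\chi v_{z_i}) \, (\tilde{\chi} w_i) = \sum_i I'_{\gamma_\lambda}(v_{z_i}) \, (\tilde{\chi} w_i) + o(\lambda^m) \, \|w\|.\]
Since $\chi w_i \in \mathcal{E}_{z_i}$, we may replace $\tilde{\chi}$ by $\tilde{\chi} - \chi$ in the last sum. By (\ref{multipliers}) and (\ref{tails}), this sum is $O(\lambda^{\frac{n+2}{2}}) \, \|w\|$. Thus $I'_{g_\lambda}(V) = o(\lambda^m)$ in $H_{\mathbf{z}}^*$. Similarly, $I'_{\gamma_\lambda}(v_{z_i}) \, ((1-\chi) v_{z_i}) = o(\lambda^{2m})$, and Taylor's formula gives
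\[I_{g_\lambda}(V) = \sum_i I_{\gamma_\lambda}(\chi v_{z_i}) = \sum_i I_{\gamma_\lambda}(v_{z_i}) + o(\lambda^{2m}).\]
Moreover,
\[\int \psi_{ik} \, (V-U) \, dx = \int (\chi^2-1) \, \varphi_{z_i,k} \, (v_{z_i} - u_{z_i}) \, dx = o(\lambda^{2m}).\]
Subtracting from $V-U$ a combination of the $Z_{jl}$ with coefficients $o(\lambda^{2m})$, we obtain $\bar{w} \in H_{\mathbf{z}}$ such that $\|\bar{w}\| = O(\lambda^m)$ and
\begin{equation}
\label{approximate}
\begin{split}
\|I'_{g_\lambda}(U+\bar{w})\|_{H_{\mathbf{z}}^*} &= o(\lambda^m), \\
I_{g_\lambda}(U+\bar{w}) &= \sum_i I_{\gamma_\lambda}(v_{z_i}) + o(\lambda^{2m}).
\end{split}
\end{equation}

\emph{Step 2: The linearized operator.} We claim that $I''_{g_\lambda}(U): H_{\mathbf{z}} \to H_{\mathbf{z}}^*$ has uniformly bounded inverse for small $\lambda$. Since it is symmetric, it is enough to bound it from below. Suppose that, along a sequence $\lambda \to 0$, there are $w \in H_{\mathbf{z}}$ with $\|w\| = 1$ and $I''_{g_\lambda}(U) \, w \to 0$ in $H_{\mathbf{z}}^*$. After passing to a subsequence, $z_i/\lambda \to \hat{z}_i$, and the functions $\lambda^{\frac{n-2}{2}} (\tilde{\chi} w_i)(\lambda x)$ converge weakly in $\mathcal{E}$ to some $\hat{w}_i \in \mathcal{E}_{\hat{z}_i}$.

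Smooth functions with compact support are dense in $\mathcal{E}_{\hat{z}_i}$. After rescaling, each of them can be corrected to an element of $H_{\mathbf{z}}$ by a combination of the $Z_{jl}$ with coefficients $o(1)$. The rescaled metrics converge locally smoothly to the Euclidean metric. Hence $\hat{w}_i$ lies in the kernel of the Euclidean form $I''(u_{\hat{z}_i})$ on $\mathcal{E}_{\hat{z}_i}$, and so $\hat{w}_i = 0$. By Rellich's theorem and the decay of $u_{\hat{z}_i}$, we conclude that $\int U^{\frac{4}{n-2}} w^2 \to 0$. Since $I''_{g_\lambda}(U)(w,w) \to 0$, this contradicts the coercivity of $L_{g_\lambda}$.

\emph{Step 3: The reduction.} The second derivative of $I_{\tilde{g}}$ is uniformly continuous on bounded subsets of $H^1(M)$. On such sets, $I_{\tilde{g}}$ and its first two derivatives depend continuously on $\tilde{g}$ in the $C^2$-topology. By Step 2, (\ref{approximate}), and the contraction mapping principle, there is $\rho > 0$ with the following property. If $\lambda$ is small and $\tilde{g}$ is close enough to $g_\lambda$, then there is a unique $w_{\mathbf{z}} \in H_{\mathbf{z}}$ with $\|w_{\mathbf{z}}\| \leq \rho$ such that $I'_{\tilde{g}}(U + w_{\mathbf{z}})$ vanishes on $H_{\mathbf{z}}$. It satisfies
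\begin{equation}
\label{distance}
\|w_{\mathbf{z}} - \bar{w}\| \leq C \, \|I'_{\tilde{g}}(U+\bar{w})\|_{H_{\mathbf{z}}^*}.
\end{equation}
By the implicit function theorem, it is $C^1$ in $\mathbf{z}$ and continuous in $(\mathbf{z},\tilde{g})$. We choose $\mathcal{U}_\lambda$ so small that its elements are within distance $\lambda$ of $g_\lambda$ in $C^3$, and that $\|w_{\mathbf{z}}\| \leq C \lambda^m$ for all of them.

Put $\mathcal{F}_{\tilde{g}}(\mathbf{z}) = I_{\tilde{g}}(U + w_{\mathbf{z}})$, and write $I'_{\tilde{g}}(U + w_{\mathbf{z}}) = \sum c_{ik} \, \psi_{ik} \, dx$. Let $\partial_{jl}$ be the derivative with respect to the $l$-th component of $z_j$. Differentiating the constraints, we obtain
\[\lambda \, \partial_{jl} \mathcal{F}_{\tilde{g}} = \sum_{i,k} c_{ik} \int \big ( \psi_{ik} \, Z_{jl} - \lambda \, (\partial_{jl} \psi_{ik}) \, w_{\mathbf{z}} \big ) \, dx.\]
The functions $\lambda \, \partial_{jl} \psi_{ik}$ are bounded in $L^{\frac{2n}{n+2}}$, so the matrix on the right is invertible for small $\lambda$. At a critical point of $\mathcal{F}_{\tilde{g}}$, the function $u = U + w_{\mathbf{z}}$ is therefore a critical point of $I_{\tilde{g}}$. Its negative part satisfies $u_- \leq |w_{\mathbf{z}}|$. Testing the equation with $u_-$ gives $\|u_-\|^2 \leq C \, \|w_{\mathbf{z}}\|^{\frac{4}{n-2}} \, \|u_-\|^2$, and hence $u_- = 0$. By \cite{Trudinger} and the maximum principle, $u$ is a smooth positive solution of (\ref{yamabe}).

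\emph{Step 4: A stable minimum.} For $\tilde{g} = g_\lambda$, (\ref{approximate}) and (\ref{distance}) give $\|w_{\mathbf{z}} - \bar{w}\| = o(\lambda^m)$. As $U + w_{\mathbf{z}}$ is critical in the directions of $H_{\mathbf{z}}$, the energies of $U + w_{\mathbf{z}}$ and $U + \bar{w}$ differ by $o(\lambda^{2m})$. Proposition \ref{model} now implies
\[\mathcal{F}_{g_\lambda}(\mathbf{z}) = 2(n-2) \, N \omega + \mu^2 \lambda^{2m} \sum_i F(z_i/\lambda) + o(\lambda^{2m}).\]
For small $\lambda$, the value at the center of $\lambda Q^N$ is strictly less than the minimum over the boundary. After shrinking $\mathcal{U}_\lambda$, the same holds for $\mathcal{F}_{\tilde{g}}$ whenever $\tilde{g} \in \mathcal{U}_\lambda$. Hence $\mathcal{F}_{\tilde{g}}$ has an interior minimum, which yields a solution $u$ with $\|u - U\| \leq C \lambda^m$.

This estimate implies (i), and (iii) follows from (i). Away from the $x_i$, the function $u$ tends to zero in $L^{\frac{2n}{n-2}}$, so the potential $u^{\frac{4}{n-2}}$ is small in $L^{\frac{n}{2}}$. Moser iteration then gives (ii). \\

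\section{Proof of the main theorem}

Part (i) follows from Corollary \ref{nowhere.dense} and Proposition \ref{obstruction}. Suppose now that $K$ satisfies the hypotheses of (ii). Let $\mathcal{X}_0$ be the set of metrics in $\mathcal{P}$ which are locally conformally flat near $K$, and let $\mathcal{X}$ be its closure in $\mathcal{P}$ with respect to the $C^\infty$-topology. The space $\mathcal{X}$ is completely metrizable, and it is non-empty by Corollary \ref{background}. In view of Baire's theorem, parts (ii) and (iii) are consequences of the following statement.

\begin{proposition}
The conclusions of (ii) and (iii) hold for all metrics in a residual subset of $\mathcal{X}$.
\end{proposition}

\textbf{Proof.}
Let $K' \subset M \setminus K$ be compact. The metrics whose Weyl tensor has no zero on $K'$ form an open subset of $\mathcal{X}$. To see that it is dense, note that the equation $W = 0$ defines a submanifold of the space of $2$-jets of metrics. Its codimension is the dimension of the space of algebraic Weyl tensors, which exceeds $n$. By Thom's transversality theorem, each $g \in \mathcal{X}_0$ is a limit of metrics $g_\nu$ with nowhere vanishing Weyl tensor. (A similar argument is used in \cite{GLM}.) If $\psi$ is a cutoff function which equals $1$ near $K'$ and $0$ near $K$, then $\psi g_\nu + (1-\psi) g$ lies in $\mathcal{X}_0$ for large $\nu$ and converges to $g$. Exhausting $M \setminus K$ by compact sets, we see that a residual set of metrics in $\mathcal{X}$ satisfies $W_g \neq 0$ on $M \setminus K$. These metrics are non-round, and $\Sigma(g) \subset K$ by (A).

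We measure distances with $g_0$. Given $\mathbf{y} = (y_1,\hdots,y_N) \in K^N$ and $\delta > 0$, we call a solution $u$ \emph{$\delta$-concentrated at $\mathbf{y}$} if the following conditions hold:
\begin{itemize}
\item $\big | \int_M \psi \, u^{\frac{2n}{n-2}} \, dvol_g - \omega \sum_i \psi(y_i) \big | \leq \delta$ for all $1$-Lipschitz functions $\psi$ with $|\psi| \leq 1$;
\item $u \leq \delta$ outside $\bigcup_i B_\delta(y_i)$;
\item $\sup_{B_\delta(y_i)} u \geq \delta^{-1}$ for each $i$.
\end{itemize}
We claim that the metrics admitting such a solution contain an open dense subset of $\mathcal{X}$. Let $g \in \mathcal{X}_0$, and let $\mathcal{U}$ be an open neighborhood of $g$ in $\mathcal{P}$. Since $K$ is nowhere dense, there are distinct points $x_i \notin K$, near which $g$ is conformally flat, such that $(1+\omega) \sum_i d(x_i,y_i) < \frac{\delta}{2}$. We apply Proposition \ref{gluing} with a set $\Omega$ whose closure is disjoint from $K$. Then $g_\lambda \in \mathcal{X}_0$, and for small $\lambda$ every metric in $\mathcal{U}_\lambda$ has a solution which is $\delta$-concentrated at $\mathbf{y}$. This proves the claim.

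Let $K_0$ be a countable dense subset of $K$. By the claim, a residual set of metrics $g \in \mathcal{X}$ has a $\frac{1}{\nu}$-concentrated solution at $\mathbf{y}$ for every $\nu \in \mathbb{N}$ and every finite tuple $\mathbf{y}$ in $K_0$. Given $S$ and $\theta$, choose tuples $\mathbf{y}_\nu$ in $K_0$ whose lengths tend to infinity, whose sets of entries converge to $S$ in the Hausdorff sense, and whose empirical measures converge weakly to $\theta$. This is possible because repetitions are allowed. Any solutions $u_\nu$ which are $\frac{1}{\nu}$-concentrated at $\mathbf{y}_\nu$ have the properties required in (iii). If $K$ is non-empty, the choice $S = K$ gives $K \subset \Sigma(g)$. \\

\textbf{Proof of Corollary \ref{classification}.}
Statement (i) follows from the theorem, since the complement of a point in $S^n$ is parallelizable.

A polyhedron is a deformation retract of an open neighborhood, so M\"obius flatness extends from the polyhedron to this neighborhood. This proves the first assertion in (ii). Over a simply connected polyhedron, a flat bundle is trivial. A stably trivial bundle of rank $n$ over a complex of dimension less than $n$ is trivial as well, and this gives the second assertion.

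For (iii), note that the complements of any two points of $M$ are diffeomorphic, and that a nowhere dense set omits some point. The condition is therefore sufficient. Conversely, suppose that the $(n-1)$-skeleton of a triangulation is a blow-up set. Then $TM$ is M\"obius flat over this skeleton, and hence over the complement of the barycenters of the $n$-simplices. These finitely many points lie in a closed coordinate ball, whose complement is diffeomorphic to the complement of a point. Finally, the complement of a point has the homotopy type of a complex of dimension less than $n$, and is simply connected if $M$ is. The last assertion therefore follows as in (ii). \\

\end{document}
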